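\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Con}{\operatorname{Con}^\omega}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cc}{\mathfrak c}
\newcommand{\as}{$\omega$-almost surely}

\begin{document}
\title{Countable fundamental groups of asymptotic cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The fundamental group of an asymptotic cone of a finitely generated group either has cardinality continuum or is countable abelian, and every countable abelian group occurs. Gromov's dichotomy holds for groups with a linear isodiametric function, and for HNN extensions and amalgamated products whose associated subgroup lies in an undistorted subgroup of this kind. It fails for a finitely presented amalgamated product over $\Z$.
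\end{abstract}

\tableofcontents

\section{Introduction}

Gromov \cite{Gr} asked whether the fundamental group of an asymptotic cone of a finitely generated group must be trivial or have the cardinality $\cc$ of the continuum. These groups can be very large \cite{EO,DS,Ve}, but the dichotomy is false. Olshanskii, Osin and Sapir \cite{OOS} found a cone with fundamental group $\Z$, and Cornulier and Tessera \cite{CT} found one with fundamental group $\Z/p$. Both examples are infinitely presented.

In the positive direction, call a group \emph{prairie} if all its cones are simply connected. Kent \cite{Ke} proved that each cone of an HNN extension or amalgamated product over proper, undistorted, prairie subgroups has trivial or uncountable fundamental group. Conner and Kent \cite{CK} obtained uncountability when short loops cannot be subdivided.

Our first result needs no hypothesis on the group. It answers in the negative the question whether the fundamental group can be countable and non-abelian \cite[Problem 7.12]{OOS}, \cite[\S2.2]{Sa}.

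\begin{thm*}[\ref{abelian} and \ref{realize}]
A group of cardinality less than $\cc$ is the fundamental group of an asymptotic cone of a finitely generated group if and only if it is countable and abelian.
\end{thm*}

The proof gives the following extension of Kent's theorem.

\begin{thm*}[\ref{split} and \ref{splitcor}]
Let $G$ be finitely generated and let $L$ be an undistorted subgroup with a linear isodiametric function. Suppose that $L=G$, or that $L$ contains the associated subgroup of a decomposition of $G$ as an HNN extension or a proper amalgamated product. Then the fundamental group of each asymptotic cone of $G$ is trivial or has cardinality $\cc$.
\end{thm*}

Prairie groups have linear isodiametric functions \cite{Gr}, and the converse is false \cite{OS1}. The associated subgroup itself may now be distorted or infinitely generated. The case $L=G$ covers every cone of a multiple HNN extension of a free group. For those groups \cite{Ke} shows only that all cones are simply connected or some cone has uncountable fundamental group.

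One would like to remove the condition on distortion, or to prove the dichotomy for all finitely presented groups. Neither is possible. The next theorem supplies the finitely presented example asked for in \cite[\S2.2]{Sa}.

\begin{thm*}[\ref{example}]
There is a finitely presented amalgamated product $G=G_1*_{\Z}G_2$ with an asymptotic cone whose fundamental group is $\Z$.
\end{thm*}

The group $G\times F_2$ splits over the undistorted subgroup $G$, so the isodiametric hypothesis cannot be dropped either. We do not determine which countable abelian groups arise from finitely presented groups.

Several ideas are borrowed. Lemma \ref{slsc} adapts Pawlikowski's proof \cite{Paw} of a theorem of Shelah \cite{Sh}. Translating a loop across a separating subgroup is Kent's method. Central extensions were used to produce small fundamental groups in \cite{OOS,CT}. Section \ref{fp} uses a variant of the $S$-machines of \cite{SBR}. Machines whose groups behave well only at certain scales appear in \cite{OS2,Ol}.

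\subsection{Definitions}

Let $G=F/R$, where $F$ is free on a finite set $S$. Elements of $R$ are \emph{relations}, and we regard them as loops in the Cayley graph. Write $\Area_r(w)$ for the least number of conjugates of relations of length at most $r$ whose product is $w$. By van Kampen's lemma, in a product of $N$ such conjugates the conjugators can be taken of length $O(|w|+Nr)$. A finitely presented group has a \emph{linear isodiametric function} if each relation $w$ bounds a van Kampen diagram whose image in the Cayley graph has diameter $O(|w|)$.

Fix a non-principal ultrafilter $\omega$ and numbers $d=(d_n)$ with $\lim^\omega d_n=\infty$. The cone $X=\Con(G,d)$ is the ultralimit of the Cayley graphs rescaled by $1/d_n$, with base point $o$. It is complete, geodesic and homogeneous. It has at most $\cc$ points, so $|\pi_1(X)|\le\cc$.

Let $\cF$ be the group of sequences $(w_n)$ in $F$ with $|w_n|=O(d_n)$, modulo equality \as. Let $\cR$ be the subgroup of sequences of relations. Let $\cR_\epsilon$ be the normal closure in $\cF$ of the sequences of relations of length at most $\epsilon d_n$. An element of $\cR$ converges to a loop in $X$. Since $\Con(F,d)$ is an $\mathbb R$-tree, this defines a homomorphism
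\[\Phi\colon\cR\to\pi_1(X,o).\]

\section{Cones with small fundamental group}

The first lemma is a form of the loop division argument of Gromov and Papasoglu \cite{Gr,Pap}.

\begin{lem}\label{dict}
\begin{enumerate}
\item[(a)] $\ker\Phi\subset\cR_\epsilon$ for every $\epsilon>0$.
\item[(b)] If $X$ is semilocally simply connected, then $\Phi$ is onto and $\ker\Phi=\cR_\epsilon$ for all small $\epsilon$.
\item[(c)] Let $\cN\subset\cR$ be a normal subgroup of $\cF$ containing some $\cR_\epsilon$. Suppose there is $N$ such that, for all $t>0$, each element of $\cN$ of length at most $td_n$ is a product of $N$ conjugates of elements of $\cN$ of length at most $td_n/2$. Then $\Phi$ is onto and $\ker\Phi=\cN$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Triangulate a null-homotopy finely. Represent the vertices by sequences in $G$, taking the boundary vertices on the given loops. Join adjacent interior pairs by geodesics. This cuts the given loops into boundedly many loops of length at most $\epsilon d_n$.

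(b) By homogeneity, all loops of small enough diameter are null-homotopic. So $\cR_\epsilon\subset\ker\Phi$ for small $\epsilon$, and every loop is homotopic to an inscribed polygon whose sides are limits of geodesics.

(c) Let $w\in\cN$ have length at most $td_n$. Its decomposition gives a map into $X$ of a disc with at most $N$ holes, whose image has diameter $O(Nt)$. The boundaries of the holes are translates of loops from $\cN$ of length at most $t/2$. Repeat inside each hole. Everything placed in a hole of the $k$th generation has diameter $O(Nt2^{-k})$. By completeness we obtain a continuous disc of diameter $O(Nt)$ bounded by $w$. Thus $\cN\subset\ker\Phi$.

Given a loop of diameter less than $\epsilon/4$, inscribe $2^k$-gons in it whose sides are limits of geodesics. Successive polygons differ by triangles from $\cR_\epsilon$ whose perimeters tend to $0$ uniformly. Filling these gives a null-homotopy. So $X$ is semilocally simply connected, and (a) and (b) finish the proof.
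\end{proof}

\begin{lem}\label{slsc}
If $X$ is not semilocally simply connected, then $|\pi_1(X)|=\cc$.
\end{lem}

\begin{proof}
We use the countable saturation of $X$. Consider countably many conditions of the form $\dist(x_p,x_q)\le a$ or $\dist(x_p,z)\le a$, with $z\in X$ given, on countably many unknown points $x_p$. Suppose they bound each $\dist(x_p,o)$. If every finite set of them can be met with arbitrarily small error, then all can be met. Indeed, for each $k$ choose representatives of a solution of the first $k$ conditions with error $1/k$. In the $n$th coordinate, use the largest $k\le n$ for which these representatives have rescaled error at most $2/k$.

Choose essential loops $\gamma_j$ at $o$ with diameters tending to $0$. For $\sigma\in\{0,1\}^{\mathbb N}$ let $\gamma_\sigma$ be the infinite concatenation of the loops $\gamma_j^{\sigma_j}$, the $j$th taking time $2^{-j}$. It depends continuously on $\sigma$ in the uniform metric. Write $\sigma\sim\tau$ if $\gamma_\sigma$ and $\gamma_\tau$ are homotopic relative to $o$.

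Say that $H\colon[0,1]^2\to X$ has modulus $m\in\mathbb N^{\mathbb N}$ if $|p-q|<1/m_i$ implies $\dist(H(p),H(q))\le1/i$ for all $i$. The set of $(\sigma,\tau,m)$ for which $\gamma_\sigma$ and $\gamma_\tau$ admit a homotopy of modulus $m$ is closed. To see this at a limit point, apply saturation to the values of $H$ at the dyadic points, and extend by completeness. Hence $\sim$ is an analytic relation. It and its classes therefore have the Baire property.

Sequences that differ in exactly one place are inequivalent. A non-meagre class would be comeagre in a cylinder, and would contain two such sequences. So every class is meagre, and $\sim$ is meagre by the Kuratowski--Ulam theorem. By Mycielski's theorem, a meagre equivalence relation on the Cantor set has $\cc$ classes. (See \cite[8.41, 19.1, 21.6]{Kec}.)
\end{proof}

Suppose now that $\pi=\pi_1(X,o)$ has cardinality less than $\cc$. By Lemmas \ref{dict} and \ref{slsc} we can fix $\epsilon>0$ with $\pi=\cR/\cR_\epsilon$. The group $F$ acts on $\pi$ through conjugation by constant sequences. Constant sequences of relations lie in $\cR_\epsilon$, so \emph{$R$ acts trivially}, and $G$ acts on $\pi$.

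\begin{lem}\label{finite}
For each $t>0$ there are a finite set $\pi_t\subset\pi$ and, \as, maps $u\mapsto[u]_n\in\pi_t$ on the relations of length at most $td_n$, with the following properties.
\begin{enumerate}
\item[(a)] $\Phi((u_n))=[u_n]_n$ \as, for every sequence of such relations.
\item[(b)] $[uv]_n=[u]_n[v]_n$ whenever all terms are defined, and $[u]_n=1$ if $|u|\le\epsilon d_n$.
\item[(c)] $[gug^{-1}]_n=g\cdot[u]_n$ for all $g\in F$ with $2|g|+|u|\le td_n$.
\end{enumerate}
\end{lem}

\begin{proof}
Give the set $B_n$ of relations of length at most $td_n$ the metric $\rho_n(u,v)=\Area_{\epsilon d_n}(u^{-1}v)$, which may take the value $\infty$. Two sequences have the same image under $\Phi$ exactly when their $\rho_n$-distance is $\omega$-bounded.

For some $k$, the set $B_n$ is \as\ covered by $k$ balls of radius $k$. Otherwise $B_n$ contains $k_n$ points at mutual distance greater than $k_n$, where $\lim^\omega k_n=\infty$. The ultraproduct of these sets has $\cc$ elements, and $\Phi$ is injective on it, a contradiction.

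Let $w^1,\dots,w^k\in\cR$ be the sequences of centres. Put $[u]_n=\Phi(w^i)$ for the least $i$ with $\rho_n(u,w^i_n)\le k$. This gives (a). If (b) failed \as, a sequence of counterexamples would contradict (a). The same argument gives (c) for the finitely many $g\in S^{\pm1}$. For each $n$ at which these statements hold, (c) follows by induction on $|g|$.
\end{proof}

\begin{thm}\label{abelian}
If $|\pi_1(X)|<\cc$, then $\pi_1(X)$ is countable and abelian, and the action of $G$ on it has finite orbits.
\end{thm}

\begin{proof}
The group $\pi$ is the union of the sets $\pi_t$, $t\in\mathbb N$. Let $u,v\in\cR$ and take $t$ large. The word $v_n$ lies in $R$, so it acts trivially on $\pi$. Hence $[v_nu_nv_n^{-1}]_n=[u_n]_n$ \as, and $\Phi(v)$ commutes with $\Phi(u)$. By (c), the orbit of $\Phi(u)$ lies in $\pi_t$.
\end{proof}

\section{Groups with separating subgroups}

We keep the assumption $|\pi|<\cc$ for one more lemma, and write $\pi$ additively. The maps $[\,\cdot\,]_n$ below are those for the parameter $4t$.

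\begin{lem}\label{cochain}
Let $t>0$. Then \as\ there is a homomorphism $\chi_n$ from the $1$-cycles of the ball of radius $td_n$ about $1$ to $\pi$ with the following property. If a loop in the ball starts at $g$ and has label $u$ of length at most $td_n$, then $\chi_n$ sends it to $g\cdot[u]_n$. In particular $\chi_n$ vanishes on loops of length at most $\epsilon d_n$.
\end{lem}

\begin{proof}
Choose a spanning tree of geodesics from $1$. Send each oriented edge to $[w]_n$, where $w$ labels the loop at $1$ formed by that edge and the tree. Conjugate a given loop by the tree path to $g$. The result is the product of the words $w$ of its edges, and all partial products have reduced length at most $4td_n$. Apply Lemma \ref{finite}(b) and (c).
\end{proof}

A subgroup $H$ \emph{separates} $G$ if $G$ is the disjoint union of two $H$-invariant sets $U^+$ and $U^-$ such that the edges between them lie in a bounded neighbourhood of $H$, while neither set does. The associated subgroup of an HNN extension or a proper amalgamated product separates. Take for $U^\pm$ the preimages, under an orbit map, of the two sides of an edge of the Bass--Serre tree.

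\begin{thm}\label{split}
Let $L$ be a finitely generated undistorted subgroup of $G$ which equals $G$ or contains a separating subgroup $H$. If $|\pi_1(\Con(G,d))|<\cc$, then
\[\pi_1(\Con(L,d))\to\pi_1(\Con(G,d))\]
is onto. If also $L$ has a linear isodiametric function, then $\Con(G,d)$ is simply connected.
\end{thm}

\begin{proof}
We may assume that $S$ contains generators of $L$. Let $x=\Phi(w)\in\pi$. We first represent $x$ by relations $v_n$ of $L$ of length $O(d_n)$. This is trivial if $L=G$, so suppose that $H$ is given. Throughout, $t$ is taken large enough for $\chi_n$ to apply to all the loops constructed.

By $H$-invariance, $U^\pm$ contains points $g$ with $|g|=\dist(g,H)$ equal to any large integer. The stabilizer of $x$ has finite index by Theorem \ref{abelian}. So it contains elements $g_n^\pm\in U^\pm$ of length $O(d_n)$ at distance more than $|w_n|+d_n$ from $H$. The loop $p_n^\pm$ labelled $w_n$ and starting at $g_n^\pm$ lies in $U^\pm$.

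By Lemma \ref{finite}(c), both sequences $g_n^\pm w_n(g_n^\pm)^{-1}$ represent $x$. Fix a small $\delta\in(0,\epsilon)$. By Lemma \ref{dict}(a), we have $p_n^+-p_n^-=\sum q_i$ as $1$-cycles, with boundedly many loops $q_i$ of length at most $\delta d_n$ within distance $O(d_n)$ of $1$. Put
\[z_n=p_n^+-\sum_{q_i\subset U^+}q_i=p_n^-+\sum_{q_i\not\subset U^+}q_i.\]
Then $\chi_n(z_n)=x$. Comparing the two expressions shows that $z_n$ is supported within $2\delta d_n$ of $H$.

Write $z_n$ as a sum of loops in its support of total length $O(d_n)$, and discard those of length at most $\delta d_n$. Cut the others into boundedly many arcs of length at most $\delta d_n$. Move the endpoints to nearest points of $H$ and join these by geodesics of $L$. As $L$ is undistorted, the resulting quadrilaterals have length at most $\epsilon d_n$ if $\delta$ is small. Connect the new loops to $1$ inside $L$. This gives a relation $v_n$ of $L$ with $|v_n|=O(d_n)$ and $\chi_n(v_n)=x$, as required.

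If $L$ has a linear isodiametric function, the cycle $v_n$ is a sum of loops of bounded length within distance $O(d_n)$ of $1$. Since $\chi_n$ vanishes on each of them, $x=0$.
\end{proof}

Multiple HNN extensions of finitely generated free groups over finitely generated subgroups have linear isodiametric functions \cite[\S4]{Ke}. So we obtain the following.

\begin{cor}\label{splitcor}
Every cone of $G$ has trivial fundamental group or one of cardinality $\cc$ in each of these cases.
\begin{enumerate}
\item[(a)] $G$ has a linear isodiametric function; for example, $G$ is a multiple HNN extension as above.
\item[(b)] $G$ is an HNN extension or proper amalgamated product, and the associated subgroup lies in an undistorted subgroup with a linear isodiametric function.
\end{enumerate}
\end{cor}

\section{Central extensions}

Let $\cS$ be a set of sequences tending to infinity that is closed under multiplication by positive constants. A group is \emph{divisible along $\cS$} if there is $N$ such that, for each $\ell\in\cS$ and all large $n$, every relation of length at most $\ell_n$ has $\Area_{\ell_n/2}\le N$. By iteration, $\Area_{\eta\ell_n}$ is then bounded in terms of $\eta>0$. Groups with at most quadratic Dehn function are divisible along every $\cS$ \cite{Pap}.

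Let $Q=F/R_Q$. Let $\Psi\colon R_Q\to Z$ be a homomorphism to an abelian group that is invariant under conjugation by $F$. Put $G=F/\ker\Psi$, a central extension of $Q$. Let $b_n/d_n\to\infty$. A \emph{local lift} of $\Psi$ consists of abelian groups $Z_n$, homomorphisms $p_n\colon Z_n\to Z$, and maps $\Lambda_n$ from the relations of $Q$ of length at most $b_n$ to $Z_n$, such that
\[p_n\Lambda_n=\Psi,\qquad\Lambda_n(uv)=\Lambda_n(u)+\Lambda_n(v),\qquad\Lambda_n(gug^{-1})=\Lambda_n(u)\]
whenever all words involved have length at most $b_n$. For $v\in Z_n$ let $\|v\|\in[0,\infty]$ be the least length of a relation $w$ with $\Lambda_n(w)=v$.

\begin{prop}\label{central}
Suppose that the following hold.
\begin{enumerate}
\item[(i)] $Q$ is divisible along the constant multiples of $d$.
\item[(ii)] For some $c>0$ and all large $n$, every non-zero $v\in\ker p_n$ has $\|v\|\ge cd_n$.
\item[(iii)] There is $C\ge1$ such that for every $k$ there is $M$ with this property, for each $t>0$ and all large $n$. If $v_1+\dots+v_k=0$ in $Z_n$ and $\|v_i\|\le td_n$, then there are $0=v_i^0,v_i^1,\dots,v_i^M=v_i$ with
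\[\sum_iv_i^j=0,\qquad\|v_i^j\|\le Ctd_n,\qquad\|v_i^j-v_i^{j-1}\|\le td_n/k.\]
\end{enumerate}
Then $\pi_1(\Con(G,d))$ is isomorphic to the group of sequences $v_n\in\ker p_n$ with $\|v_n\|=O(d_n)$, modulo equality \as.
\end{prop}

\begin{proof}
Let $\cR$ refer to $G$. The map $(w_n)\mapsto(\Lambda_n(w_n))$ is a homomorphism from $\cR$ onto the stated group. Its kernel $\cN$ is normal in $\cF$, and contains some $\cR_\epsilon$ by (ii). It remains to check the hypothesis of Lemma \ref{dict}(c).

Let $|w|\le\ell=td_n$ and $\Lambda_n(w)=0$. Write $\equiv$ for equality in $F$ up to a bounded number of conjugates of relations of length at most $\ell/2$ on which $\Lambda_n$ vanishes. The bound must not depend on $t$ or $n$. Put $\eta=1/(8C+8)$. By (i),
\[w=\prod_{i=1}^kg_iw_ig_i^{-1},\qquad|w_i|\le\eta\ell,\quad|g_i|=O(k\ell),\]
where $k$ depends only on $\eta$. We have $[g,w_i]\equiv1$ whenever $|g|\le\ell/8$. Hence $w\equiv\prod w_i$.

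Let $v_i=\Lambda_n(w_i)$, and apply (iii) with $\eta t$ in place of $t$. Let $\sigma(v)$ be a shortest relation with value $v$. Then
\[w_i\equiv\sigma(v_i),\qquad\sigma(v_i^j)\equiv\sigma(v_i^{j-1})\,\sigma(v_i^j-v_i^{j-1}),\]
and the words $\sigma(v_i^j-v_i^{j-1})$ commute up to $\equiv$. Therefore
\[w\equiv\prod_j\prod_i\sigma(v_i^j-v_i^{j-1}).\]
Each inner product has length at most $\eta\ell$ and value $0$. So $w\equiv1$.
\end{proof}

The next construction is modelled on the embedding of a group in its contractible group of step functions \cite{HM}.

\begin{thm}\label{realize}
Every countable abelian group $A$ is the fundamental group of an asymptotic cone of a $2$-generated group.
\end{thm}

\begin{proof}
Let $a_1,a_2,\dots$ generate $A$. Put $|a|=\min\{\sum j|c_j|:a=\sum c_ja_j\}$, so that balls are finite. Choose a finite quotient $A_n$ of $\langle a_1,\dots,a_n\rangle$ that is injective on the ball of radius $n$. Give it the quotient length. The bounded sequences in the ultraproduct of the $A_n$ form a group isomorphic to $A$. Put
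\[m_n=n^2(1+\operatorname{diam}A_n),\qquad\bar A_n=A_n^{m_n}/\text{diagonal},\qquad Z=\bigoplus\bar A_n.\]

We choose integers $L_n\ge100n^2m_n$ inductively and put $d_n=m_nL_n$. For $i\le m_n$ and $j\le n$, let $R_{n,i,j}\in F(x,y)$ be a product of $100j$ blocks $xy^e$ with $L_n\le e<2L_n$. No exponent $e$ is used twice. Let $\Psi(R_{n,i,j})\in\bar A_n$ be the class of $a_j$ placed in the $i$th coordinate. We require $L_n\ge nd_{n-1}$. We also require that each element of $\bigoplus_{k<n}\bar A_k$ be a sum of values of earlier relators or their inverses of total length at most $L_n$.

A piece of $R_{n,i,j}$ has length at most $4L_n$. So these words give a $C'(1/8)$ presentation, without proper powers, of a group $Q$. We use three standard facts \cite{LS,St}. First, the presentation is aspherical, so $R_Q/[F,R_Q]$ is free abelian on the relators and $\Psi$ extends to $R_Q$. Second, Dehn's algorithm writes each relation $w$ as a product of conjugates of relators of total length at most $4|w|$. Third, a finite subpresentation with relators of length at most $r$ defines an $O(r)$-hyperbolic group.

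Put $b_n=L_{n+1}$. Relations of length at most $b_n$ follow from the relators of stages up to $n$, which have length $o(d_n)$. In an $o(d_n)$-hyperbolic graph, geodesics from one point to equally spaced points of a loop fellow travel. Cutting the strips between them into short quadrilaterals proves (i).

Let $Z_n=\bigl(\bigoplus_{k<n}\bar A_k\bigr)\oplus A_n^{m_n}$, with the obvious maps $\Lambda_n$ and $p_n$. Let $\nu(v)$ be the least total length of relators whose values, with signs, sum to $v$. Then $\nu/4\le\|\cdot\|\le\nu$ on elements with $\nu\le b_n$ or $\|\cdot\|\le b_n$. The kernel of $p_n$ is the diagonal copy of $A_n$, and there $100d_n|a|\le\nu(a)\le200d_n|a|$. This gives (ii) and identifies the group in Proposition \ref{central} with $A$.

Finally, $\nu$ is a sum of contributions from $m_n+1$ coordinates, each of size $o(d_n)$. Given $v_1,\dots,v_k$ as in (iii), divide the coordinates into $8k^2+1$ blocks, each contributing at most $td_n/k$ to $\sum\nu(v_i)$. Let $v_i^j$ be the restriction of $v_i$ to the first $j$ blocks. This proves (iii) with $C=4$.
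\end{proof}

\section{A finitely presented amalgamated product}\label{fp}

By Theorem \ref{split}, a finitely presented example must have relations that can be filled only far away. We produce them at a sparse sequence of scales, and keep the group divisible in between. In this section $\lesssim$ means inequality up to an absolute constant factor. Put
\[D_0=r_0=0,\qquad D_{j+1}=2^{D_j},\qquad r_{j+1}=r_j+D_j+1.\]
Thus $r_n\lesssim D_{n-1}=\log_2D_n$ for $n\ge2$, while $r_{n+1}>D_n$.

\subsection{A counter machine}

A \emph{configuration} is a vector $\xi=(s;x,y,i,r,h)\in\Z^6$, with $\ell^1$-norm $|\xi|$. The coordinate $s$ is its \emph{state}. The counters may be negative. The set $\Theta$ of \emph{rules} consists of six rules $\theta_s$, which apply in state $s$ and preserve it, and seven transitions.
\[
\begin{array}{c|l}
\text{rule}&\text{effect}\\\hline
\theta_0&y+1\\
\theta_1&y-1,\ x+1,\ h+1\\
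\theta_2&x-2,\ y+1\\
\theta_3&y-1,\ x+1\\
\theta_4&i-1,\ x+1\\
\theta_5&h-1\\
&
\end{array}
\qquad
\begin{array}{c|l|l}
\text{transition}&\text{applies if}&\text{effect}\\\hline
0\to1&x=h=0&\\
1\to2&y=i=r=0&\\
2\to3&x=0&\\
3\to2&y=0&i+1,\ r+1\\
2\to4&x=1,\ y=0&x-1\\
4\to2&y=i=0&r+1\\
2\to5&x=y=i=0&
\end{array}
\]
The rules define a graph on the configurations. A \emph{computation} is a path in this graph, whose edges may be traversed in either direction. Its \emph{history} is its label, a word in $\Theta^{\pm1}$. It is \emph{reduced} if it does not backtrack. Let $O$ be the zero vector and $O_j=(5;0,0,0,r_j,0)$.

\begin{lem}\label{machine}
\begin{enumerate}
\item[(a)] The component of $O$ is a tree containing every $O_j$. The reduced history $u_j$ from $O$ to $O_j$ has exponent sum $D_j$ in $\theta_0$, and $D_j\le|u_j|\lesssim D_j+1$.
\item[(b)] Each $\xi$ in this component is joined by a computation of length $\lesssim|\xi|+1$ either to $O$ or to some $O_j$ with $r_j\lesssim|\xi|+1$.
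\item[(c)] For $n\ge2$, a reduced computation from $\xi$ to $\xi'$ of length less than $D_n$ has length $\lesssim|\xi|+|\xi'|+D_{n-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Call the orbits of the rules $\theta_s$ \emph{lines}. The \emph{core} is the subgraph on states $1$ to $4$. A \emph{checkpoint} is a configuration in state $2$ with $y=0$. We write it as $(x,i,r)$, since $h$ is constant in states $2$, $3$ and $4$. By inspection, the reduced core computations between consecutive checkpoints are the following moves and their inverses:
\begin{align*}
(x,i,r)&\mapsto(x/2,i+1,r+1)&&\text{for even $x$, of length }|x|+2,\\
(1,i,r)&\mapsto(i,0,r+1)&&\text{of length }|i|+2.
\end{align*}
They define a partial map $f$ that increases $r$. So a reduced core computation between checkpoints consists of forward moves followed by backward moves. If two checkpoints have the same image under $f$, then that image has $i=0$ and one of the two has $i=-1$.

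\medskip\noindent\textbf{Claim 1.} \emph{A reduced core computation from $\xi$ to $\xi'$ has length $\lesssim|\xi|+|\xi'|+1$. Its first checkpoint, if any, occurs after $\lesssim|\xi|+1$ steps. The length between its first and last checkpoints is $\lesssim1$ plus the sum of $|x|+|i|$ over these two.}

Before meeting a checkpoint the computation follows at most two lines. It leaves a line, or meets a checkpoint, only where a counter that varies along the line vanishes. This proves the second assertion, and the first when there is no checkpoint.

Consider forward moves from $(x,i,r)$ with $x\ne0$. Repeated halving takes $\lesssim|x|$ steps. If it ends at $x=1$, the next move takes $\lesssim|i|+|x|$ steps and leads to a checkpoint with $i=0$. Each later round starts from some $(w,0,\cdot)$, takes $\lesssim|w|$ steps, and either stops or leads to $(\log_2w,0,\cdot)$. So the total length until $x=0$ is $\lesssim|x|+|i|$. Once $x=0$, each move has length $2$ and raises $i$ by $1$. A forward run ending with $i=i'$ therefore has length $\lesssim|x|+|i|+|i'|+1$. Where forward moves change to backward moves we have $i'=0$. The claim follows.

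\medskip A \emph{gate} is a core configuration adjacent to state $0$ or $5$. A \emph{passage} is a non-trivial reduced core computation between gates.

\medskip\noindent\textbf{Claim 2.} \emph{Up to inversion there is exactly one passage for each $j\ge0$, and there are no others. It runs from $(1;0,D_j,0,0,0)$ to $(2;0,0,0,r_j,D_j)$, and its length is at least $D_j$ and $\lesssim D_j+1$. A reduced core computation from any $\xi$ to a gate has length $\lesssim|\xi|+1$.}

A line in state $1$ has at most one gate, and at most one edge to the rest of the core. If it has both, it leads from the gate $(1;0,w,0,0,0)$ to the checkpoint $(w,0,0)$ with $h=w$. The gates in state $2$ are the checkpoints $(0,0,r)$.

The condition $i\ge0$ is preserved by $f$, and $f$ is injective where it holds. So if two checkpoints with $i=0$ are joined in the core, one lies on the forward orbit of the other. In particular, distinct checkpoints with $i=r=0$ are never joined. The forward orbit of $(0,0,r)$ never returns to $i=0$. Finally, $(w,0,0)$ reaches $(0,0,r)$ exactly when $(w,r)=(D_j,r_j)$ for some $j$. With Claim 1, this describes the passages.

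For a gate in state $2$, the last assertion follows from Claim 1, since $x=i=0$ there. Consider a gate in state $1$. If $\xi$ is on its line, the length is the value of $|h|$ at $\xi$. Otherwise the computation meets no other line in state $1$, so $h=w$ at $\xi$. The gate then has norm $\lesssim|\xi|+1$, and Claim 1 applies.

\medskip Now cut an arbitrary reduced computation into maximal pieces in the core and pieces in states $0$ and $5$. The core pieces that are neither first nor last are passages. A line in state $5$ is adjacent to at most one passage, because the $r_j$ are distinct. So consecutive passages are separated by state $0$. Hence there are at most two passages and at most three pieces in states $0$ and $5$.

In (c), each passage has $j<n$, so its length and the norms of its ends are $\lesssim D_{n-1}$. If the whole computation is in the core, use Claim 1. Otherwise Claim 2 bounds the first and last core pieces. Each remaining piece has length at most the sum of the norms of its ends. This proves (c).

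A reduced computation from $O$ consists of a piece in state $0$, then possibly a passage and a piece in state $5$, then possibly a final core piece. So it never returns to $O$. The history $u_j$ consists of $\theta_0^{D_j}$, the $j$th passage with its two adjacent transitions, and $\theta_5^{D_j}$. This proves (a). For (b), the final core piece has length $\lesssim|\xi|+1$ by Claim 2. It is preceded by a configuration of norm $\lesssim|\xi|+1$ on the line through $O$ or through some $O_j$.
\end{proof}

\subsection{Two subgroups of a right-angled Artin group}

Let $B=\Z^6$, written multiplicatively. Each rule $\theta$ applies to exactly one coset $p_\theta B_\theta$ of a coordinate subgroup $B_\theta$, and sends $p_\theta b$ to $p'_\theta b$. Define the right-angled Artin group
\[\Gamma=\langle B,\Theta\mid[\theta,B_\theta]=1\text{ for }\theta\in\Theta\rangle.\]
Let $\varphi$ be its automorphism that fixes $B$ and sends $\theta$ to $p_\theta^{-1}\theta p'_\theta$. Put $H=\langle\Theta\rangle$ and $K=\varphi(H)$. We generate $\Gamma$ by $\Theta$, $\varphi(\Theta)$ and the basis of $B$. The retractions onto $H$, $K$ and $B$ show that the free groups $H$ and $K$ are isometrically embedded and that $B$ is undistorted.

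View $\Gamma$ as a multiple HNN extension of $B$. Britton's lemma gives, for reduced words $u,u'\in H$ and $\xi\in B$:
\begin{equation}\label{britton}
u^{-1}\xi\varphi(u')\in B\iff u=u'\text{ is the history of a computation from }\xi.
\end{equation}
In that case $u^{-1}\xi\varphi(u)$ is the last configuration. In particular $u_j^{-1}\varphi(u_j)=O_j$, and $H\cap K=1$ by Lemma \ref{machine}(a).

A \emph{rail} is a geodesic segment in one of the trees $gH$ or $gK$. Its \emph{type} is $H$ or $K$ accordingly. The \emph{gap} between a rail from $v$ to $w$ and one from $v'$ to $w'$ is $\dist(v,v')+\dist(w,w')$.

\begin{lem}\label{rails}
\begin{enumerate}
\item[(a)] For $\alpha\in H$ and $\beta\in K$ there is $u\in\{1,u_0,u_1,\dots\}$ with
\[\dist(\alpha,u)+\dist(u,\varphi(u))+\dist(\varphi(u),\beta)\lesssim\dist(\alpha,\beta)+1.\]
\item[(b)] Two rails of different types, of length less than $D_n$ and with gap $\delta$, have length $\lesssim\delta+D_{n-1}$.
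\item[(c)] On two rails of the same type with gap $\delta$, points dividing them in the same ratio are at distance $\lesssim\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
The projection of $\Gamma$ to its Bass--Serre tree is $1$-Lipschitz, and is isometric on rails.

(a) The projections of the rails from $1$ to $\alpha$ and $\beta$ agree except for at most $\dist(\alpha,\beta)$ final edges each. By (\ref{britton}), their common part is the history of a computation from $O$ to a configuration of norm $\lesssim\dist(\alpha,\beta)$. Apply Lemma \ref{machine}(a) and (b).

(b) If one rail is longer than $2\delta$, the projections share a segment whose ends are within $\delta$ of their ends. By (\ref{britton}), this segment is the history of a reduced computation between configurations of norm $\lesssim\delta$. Apply Lemma \ref{machine}(c).

(c) Rails of type $H$ are geodesics in the universal cover of the Salvetti complex, which is CAT(0). So the assertion follows from convexity of the metric. Additive errors are harmless, as the rails coincide when $\delta=0$. For type $K$, apply the bi-Lipschitz map $\varphi^{-1}$.
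\end{proof}

\subsection{Dividing loops}

We need a criterion for an amalgamated product $G_1*_EG_2$ to be divisible. Generate it by the disjoint union of finite generating sets of the factors, and call the left cosets of $E$ \emph{walls}.

\begin{lem}\label{ladder}
Suppose that the factors are isometrically embedded and divisible along $\cS$. Suppose there is $C\ge1$ such that for every $\eta\in(0,1)$ there is $M$ with the following property, for each $\ell\in\cS$ and all large $n$.
\begin{quote}
Let $v,w$ lie in a wall $W$ and $v',w'$ in a wall $W'$, with $\dist(v,w)\le\ell_n$ and $\dist(v,v')+\dist(w,w')\le\eta\ell_n$. Then there are $v=v_0,\dots,v_M=w$ in $W$ and $v'=v'_0,\dots,v'_M=w'$ in $W'$ with all $\dist(v_i,v_{i+1})$ and $\dist(v_i,v'_i)$ at most $C\eta\ell_n$.
\end{quote}
Then $G_1*_EG_2$ is divisible along $\cS$.
\end{lem}

\begin{proof}
Put $\eta=1/(12C+10)$ and write $\ell$ for $\ell_n$. A loop of length at most $\ell$ projects to a closed path in the Bass--Serre tree. Cancelling backtracks one at a time shows that this path factors through a finite tree $\tau$, crossing each edge of $\tau$ exactly twice. Weight each vertex of $\tau$ by the number of letters read there.

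Root $\tau$, and repeatedly cut off a minimal subtree of weight greater than $\eta\ell$ below a vertex, marking that vertex. Also mark the root and the branch points of the subtree spanned by the marked vertices. We obtain a set $Y$ of at most $2/\eta+2$ vertices. Each component of $\tau\setminus Y$ has weight at most $\eta\ell$ and is adjacent to at most two vertices of $Y$.

Fewer than $|Y|$ components are adjacent to two vertices $y,y'\in Y$. The loop crosses such a component in two arcs, from $v$ to $v'$ and from $w'$ to $w$, to which the hypothesis applies. Join consecutive $v_i$ by geodesics in the coset of a factor given by $y$, and consecutive $v'_i$ by geodesics in the coset given by $y'$. Join $v_i$ to $v_i'$. This cuts out $M$ loops of length at most $(6C+1)\eta\ell\le\ell/2$.

One loop remains for each $y\in Y$. Its length is $O(\ell)$, with a constant depending only on $C$ and $M$. It lies in the coset given by $y$, apart from excursions of length at most $\eta\ell$. Divide it into boundedly many arcs of length at most $2\eta\ell+1$ with ends in that coset, and replace each arc by a geodesic in the coset. This cuts off boundedly many loops of length at most $\ell/2$. What is left is a loop in a factor, and the factor is divisible.
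\end{proof}

Take five copies $\Gamma_i$ of $\Gamma$, with subgroups $H_i$ and $K_i$. Define
\[P=\Gamma_1*_K\Gamma_2*_H\Gamma_3*_K\Gamma_4*_H\Gamma_5,\qquad E=\langle H_1,K_5\rangle\le P,\qquad Q_0=P*_EP',\]
where $P'$ is a second copy of $P$ and all gluing maps are identities. These groups are finitely presented. Folding one copy onto another gives retractions that take generators to generators. So $P$, its partial amalgams and all copies of $\Gamma$ are isometrically embedded in $Q_0$. Since $H\cap K=1$, normal forms give $E=H_1*K_5$.

Let $c_j\in E$ be $u_j^{-1}$, read in $H_1$, times $\varphi(u_j)$, read in $K_5$. The six elements
\begin{equation}\label{six}
u_j\in H_1,\ \ \varphi(u_j)\in K_2,\ \ u_j\in H_3,\ \ \varphi(u_j)\in K_4,\ \ u_j\in H_5,\ \ \varphi(u_j)\in K_5
\end{equation}
differ successively by copies of $O_j^{\pm1}$. So their mutual distances, and $|c_j|$, are $\lesssim r_j+1$.

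\begin{lem}\label{edge}
\begin{enumerate}
\item[(a)] Give the basis elements of $H_1$ and $K_5$ weight $1$, and give $c_j$ weight $r_j+1$. Each $v\in E$ is represented by a word in these letters of total weight $\lesssim|v|$, where $|v|$ is the length in $P$.
\item[(b)] Let $v,w\in E$, and let $v',w'$ lie in a coset $g'E\ne E$ in $P$. Put $\delta=\dist(v,v')+\dist(w,w')$. Then some rail in a coset of $H_1$ or $K_5$ in $E$ has its ends at distance $\lesssim\delta$ from $v$ and $w$ respectively.
\end{enumerate}
\end{lem}

\begin{proof}
In the Bass--Serre tree of $P$, let $\Sigma$ be the path with vertices $\Gamma_1,\dots,\Gamma_5$. Call its translates \emph{spines}, and the three inner vertices of a spine its \emph{middle} vertices. The union $T=E\Sigma$ is a subtree in which middle vertices have degree $2$. For $v,w\in E$, the geodesic $I$ from $v\Gamma_1$ to $w\Gamma_1$ is a concatenation of spines $g\Sigma$ with $g\in E$. Consecutive elements $g$ differ by an element of $H_1$ or $K_5$.

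A path in $P$ meets, in order, the cosets corresponding to the edges of the tree geodesic between its ends. Suppose it meets the two edge cosets at a middle vertex of $g\Sigma$ in points $p$ and $p'$. These cosets have different types, and both contain $g$. By Lemma \ref{rails}(a) and (\ref{six}), there are points of $gH_1$ and $gK_5$ at distance $\lesssim\dist(p,p')+1$ from $p$. These points are equal, or differ by some $c_j$ with $r_j\lesssim\dist(p,p')+1$. Call them \emph{anchors} of the spine. For consecutive spines of $I$, the anchors at the common end lie in one coset of $H_1$ or $K_5$.

(a) Apply this to a geodesic from $1$ to $v$, at the central vertex of every spine of $I$. There are $\lesssim|v|$ spines. Passing through all the anchors in order, and following rails between spines, gives the required word.

(b) The subtrees $T$ and $g'T$ do not share both edges at a middle vertex. Indeed, such a pair of edges has trivial stabilizer because $H\cap K=1$, so sharing it would force $g'\in E$. Hence the projection $J$ of $g'T$ to $I$ is a segment with no middle vertex in its interior. So each spine of $I$ has a middle vertex outside $J$; choose one.

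If it precedes $J$, a geodesic from $v$ to $v'$ meets both edge cosets there. The spine then has anchors at distance $\lesssim\delta$ from $v$. If it follows $J$, the spine has anchors at distance $\lesssim\delta$ from $w$. The spines of the first kind precede those of the second. Join the last anchor of the first kind to the first anchor of the second kind by a rail. If one kind does not occur, use $v$ or $w$ instead.
\end{proof}

Let $\cS$ be the set of sequences $\ell$ such that $D_n^\alpha\le\ell_n\le D_n^{1-\alpha}$ for some $\alpha>0$ and all large $n$. Note that $D_{n-1}=o(\ell_n)$.

\begin{prop}\label{divisible}
The group $Q=Q_0*\Z^2$ is divisible along $\cS$.
\end{prop}

\begin{proof}
A \emph{chain} is a sequence of rails in which consecutive rails lie in a common coset of a copy of $\Gamma$. Its \emph{cost} is the sum of the gaps. Two rails in a common coset of $P$ or $P'$ are joined by a chain whose cost is their gap. To obtain it, take geodesics between corresponding ends, and join by rails the points where they meet each intervening edge coset.

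Consider a chain of cost $\lesssim\eta\ell_n$ whose first rail has length $\lesssim\ell_n$. The lengths of its rails differ by at most the cost, so they are less than $D_n$. If two consecutive rails have different types, Lemma \ref{rails}(b) shows that all the rails have length $\lesssim\eta\ell_n$. Otherwise, summing the estimates of Lemma \ref{rails}(c) shows that corresponding points of the first and last rails are at distance $\lesssim\eta\ell_n$. In both cases, equally spaced vertices on these two rails give points $v_i,v'_i$ as in Lemma \ref{ladder}, with $C$ an absolute constant.

The CAT(0) group $\Gamma$ is divisible. The previous paragraphs verify Lemma \ref{ladder} for each of the four amalgamations defining $P$. So $P$ is divisible.

Next consider $Q_0$. Suppose first that $W=W'$. Apply Lemma \ref{edge}(a) to $v^{-1}w$. Since $r_{n+1}>D_n$, only $c_j$ with $j\le n$ occur, so each letter has length $\lesssim D_{n-1}$. Group the letters into $O(1/\eta)$ blocks of weight $\lesssim\eta\ell_n$. This gives the $v_i$, and we take $v'_i=v_i$ for $0<i<M$.

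If $W\ne W'$, let $W=W_0,\dots,W_m=W'$ be the walls along the geodesic in the Bass--Serre tree of $Q_0$. Geodesics from $v$ to $v'$ and from $w$ to $w'$ meet them in order, in points $x_i$ and $y_i$. The numbers $\delta_i=\dist(x_{i-1},x_i)+\dist(y_{i-1},y_i)$ have sum at most $\eta\ell_n$. Apply Lemma \ref{edge}(b) on both sides of each pair $W_{i-1},W_i$. We get a rail in $W_{i-1}$ with ends $\lesssim\delta_i$ from $x_{i-1},y_{i-1}$, and a rail in $W_i$ with ends $\lesssim\delta_i$ from $x_i,y_i$. In the resulting sequence of $2m$ rails, neighbours lie in a common coset of $P$ or $P'$. So the sequence extends to a chain of cost $\lesssim\eta\ell_n$. Its first rail lies in $W$ and its last in $W'$, with ends $\lesssim\eta\ell_n$ from the four given points. Thus Lemma \ref{ladder} applies to $Q_0$.

For the free product with $\Z^2$, the walls are points and the hypothesis of Lemma \ref{ladder} is trivial.
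\end{proof}

\subsection{The central extension}

Let $\psi\colon E\to\Z$ be the homomorphism that is the exponent sum of $\theta_0$ on $H_1$ and vanishes on $K_5$. Then $\psi(c_j)=-D_j$.

Consider a loop in $Q_0$. At each vertex $g$ where it changes from letters of $P$ to letters of $P'$, or back, it crosses the wall $W=gE$ with sign $+$ or $-$. Choose a point $g_W$ in each wall, and form the sum
\begin{equation}\label{cocycle}
\sum\pm\,\psi(g_W^{-1}g)
\end{equation}
over all crossings. The signs at each wall add up to zero. So the sum is independent of the points $g_W$ and is invariant under translation. It is additive and is unchanged by free reduction.

For a relation $w$ of $Q$, let $\Psi(w)$ be the sum (\ref{cocycle}) for its projection to $Q_0$, plus the signed area enclosed by its projection to $\Z^2$. This is a conjugation-invariant homomorphism onto $\Z$. Let $G=F/\ker\Psi$. It is a central extension of $Q$ by $\Z$, so it is finitely presented. It is the amalgamated product, over this $\Z$, of the preimages $G_1$ of $Q_0$ and $G_2$ of $\Z^2$.

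\begin{thm}\label{example}
There is a scaling sequence $d$ such that $\pi_1(\Con(G,d))\cong\Z$ for every non-principal ultrafilter $\omega$.
\end{thm}

\begin{proof}
Throughout, $n$ is large. Map $\hat E=E*\langle c\rangle$ onto $E$ by $c\mapsto c_n$.

\medskip\noindent\textbf{Claim 1.} \emph{The kernel of this map has no non-trivial element of length less than $D_n/2$.}

Write $c_n=\alpha^{-1}\beta$ with $\alpha\in H_1$ and $\beta\in K_5$, both of length at least $D_n$. Substitute this in a short reduced word involving $c$. Between the midpoints of two consecutive letters $c^{\pm1}$ we read $\beta g\alpha^{-1}$, $\alpha g\beta^{-1}$, $\beta g\beta^{-1}$ or $\alpha g\alpha^{-1}$. Here $|g|<D_n/2$, and $g\ne1$ in the last two cases. Each of these is non-trivial in $H_1*K_5$. Its first and last syllables lie in the same free factors as its first and last terms. Similarly the two end segments cannot cancel up to a midpoint. So no cancellation crosses a midpoint, which proves the claim.

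\medskip Let $v\in E$ have length at most $D_n^{4/5}$ in $P$. In the word from Lemma \ref{edge}(a), replace $c_n$ by $c$, and write each $c_j$ with $j<n$ in the basis of $E$. This gives a lift $\hat v\in\hat E$ of length $\lesssim D_{n-1}|v|$. By Claim 1, lifts of this length are unique, and $\widehat{vw}=\hat v\hat w$ whenever all three are defined.

Let $\hat\psi\colon\hat E\to\Z^2$ equal $(\psi,0)$ on $E$ and send $c$ to $(0,1)$. Put $b_n=D_n^{3/4}$. For a relation of length at most $b_n$, define $\Lambda_n$ in the same way as $\Psi$, with two changes. Use $\hat\psi(\hat v)$ in place of $\psi(v)$, with the points $g_W$ within $O(b_n)$ of $1$. Add the signed area to the first coordinate. This is a local lift of $\Psi$, with $Z_n=\Z^2$ and $p_n(\lambda,m)=\lambda-D_nm$.

Choosing the points $g_W$ on the loop gives the first estimate below:
\begin{equation}\label{bounds}
|\Lambda_n(w)|\lesssim D_{n-1}|w|^2,\qquad\|(\lambda,m)\|\lesssim\sqrt{|\lambda|}+D_{n-1}|m|.
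\end{equation}
The second holds whenever its right side is $o(b_n)$. It comes from loops in $\Z^2$ and from the loop that reads $c_n$ in $P$ and returns in $P'$, whose value is $\pm(0,1)$.

The kernel of $p_n$ is generated by $\kappa_n=(D_n,1)$. Put $d_n=\|\kappa_n\|$. By (\ref{bounds}),
\[(D_n/D_{n-1})^{1/2}\lesssim d_n\lesssim D_n^{1/2}.\]
So $d\in\cS$ and $b_n/d_n\to\infty$. Condition (i) of Proposition \ref{central} holds by Proposition \ref{divisible}.

Let $\Omega(\ell)\subset\mathbb R^2$ be the convex hull of $\{v:\|v\|\le\ell\}$. It is a symmetric polygon, and $\Omega(\ell)+\Omega(\ell)\subset\Omega(2\ell)$ for $2\ell\le b_n$. By Proposition \ref{divisible} there is an integer $N\ge2$ such that
\begin{equation}\label{doubling}
\Omega(\ell)\subset N\,\Omega(\ell/2)\qquad\text{for all }D_n^{1/8}\le\ell\le D_n^{2/3}.
\end{equation}

\noindent\textbf{Claim 2.} \emph{If $D_n^{1/3}\le\ell\le D_n^{2/3}$ and $v\in\Z^2\cap\Omega(\ell)$, then $\|v\|\le C_1\ell$, where $C_1=2N+1$.}

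By (\ref{doubling}), a lattice point of $2\Omega(\ell)$ has the form $t_1s_1+t_2s_2$ with $\|s_i\|\le\ell/2$, $t_i\ge0$ and $t_1+t_2\le2N$. Subtract $\lfloor t_1\rfloor s_1+\lfloor t_2\rfloor s_2$, which has norm at most $N\ell$. What remains is a lattice point of $2\Omega(\ell/2)$. Repeat until the scale is below $D_n^{1/8}$. The subtracted terms have total norm at most $2N\ell$. By (\ref{bounds}), the last remainder has norm $\lesssim D_{n-1}^2D_n^{1/4}=o(\ell)$. This proves the claim.

\medskip We verify (iii). Let $v_1+\dots+v_k=0$ with $\|v_i\|\le\ell=td_n$, and let $M=N^q$. Then $jv_i/M\in\Omega(\ell)$ for $0\le j\le M$, and $v_i/M\in\Omega(2^{-q}\ell)$. Choose lattice points $v_i^j$ within $O(k)$ of $jv_i/M$, exact for $j=0$ and $j=M$, with $\sum_iv_i^j=0$. For large $n$ the polygon $\Omega(2^{-q}\ell)$ contains any fixed ball. So Claim 2 gives
\[\|v_i^j\|\le2C_1\ell,\qquad\|v_i^j-v_i^{j-1}\|\le2^{1-q}C_1\ell.\]
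Choosing $q$ large in terms of $k$ proves (iii).

Finally, suppose that $\|j\kappa_n\|\le td_n$ and $|j|\ge N^q$. By (\ref{doubling}), $\kappa_n\in\Omega(2^{-q}td_n)$, so Claim 2 gives $2^q\le C_1t$. The case $q=0$ proves (ii). The general case shows that a sequence $j_n\kappa_n$ has norm $O(d_n)$ only if $j_n$ is $\omega$-bounded, and the converse is clear. Such sequences form a group isomorphic to $\Z$. Proposition \ref{central} completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CK} G. Conner and C. Kent, Local topological properties of asymptotic cones of groups, \emph{Algebr. Geom. Topol.} 14 (2014), 1413--1439.
\bibitem{CT} Y. Cornulier and R. Tessera, Dehn function and asymptotic cones of Abels' group, \emph{J. Topol.} 6 (2013); arXiv:1203.4696.
\bibitem{DS} C. Dru\c tu and M. Sapir, Tree-graded spaces and asymptotic cones of groups, \emph{Topology} 44 (2005).
\bibitem{EO} A. Erschler and D. Osin, Fundamental groups of asymptotic cones, \emph{Topology} 44 (2005).
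\bibitem{Gr} M. Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, 1993.
\bibitem{HM} S. Hartman and J. Mycielski, On the imbedding of topological groups into connected topological groups, \emph{Colloq. Math.} 5 (1958).
\bibitem{Kec} A. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.
\bibitem{Ke} C. Kent, Asymptotic cones of HNN extensions and amalgamated products, \emph{Algebr. Geom. Topol.} 14 (2014), 551--595; arXiv:1210.4420.
\bibitem{LS} R. Lyndon and P. Schupp, \emph{Combinatorial group theory}, Springer, 1977.
\bibitem{Ol} A. Yu. Olshanskii, Groups with undecidable word problem and almost quadratic Dehn function, \emph{J. Topol.} 5 (2012); arXiv:1104.1476.
\bibitem{OOS} A. Yu. Olshanskii, D. Osin and M. Sapir, Lacunary hyperbolic groups, \emph{Geom. Topol.} 13 (2009); arXiv:math/0701365.
\bibitem{OS1} A. Yu. Olshanskii and M. Sapir, Groups with non-simply connected asymptotic cones, arXiv:math/0501542.
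\bibitem{OS2} A. Yu. Olshanskii and M. Sapir, A finitely presented group with two non-homeomorphic asymptotic cones, arXiv:math/0504350.
\bibitem{Pap} P. Papasoglu, On the asymptotic cone of groups satisfying a quadratic isoperimetric inequality, \emph{J. Differential Geom.} 44 (1996).
\bibitem{Paw} J. Pawlikowski, The fundamental group of a compact metric space, \emph{Proc. Amer. Math. Soc.} 126 (1998).
\bibitem{Sa} M. Sapir, Some group theory problems, arXiv:0704.2899.
\bibitem{SBR} M. Sapir, J.-C. Birget and E. Rips, Isoperimetric and isodiametric functions of groups, \emph{Ann. of Math.} 156 (2002).
\bibitem{Sh} S. Shelah, Can the fundamental (homotopy) group of a space be the rationals?, \emph{Proc. Amer. Math. Soc.} 103 (1988).
\bibitem{St} R. Strebel, Small cancellation groups, appendix to \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.
\bibitem{Ve} A. Velut, Fundamental groups of asymptotic cones of Lie groups with the SOL obstruction, arXiv:2608.30767.
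\end{thebibliography}

\end{document}
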